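# The Jacobian ideal detects normal crossings: Faber's conjectures and a Rose–Terao–Yuzvinsky theorem for all hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every characteristic, that a reduced hypersurface has normal crossings exactly where its Jacobian ideal equals its conductor. Hence a free divisor with normal crossings in codimension one has normal crossings everywhere, and so does a hypersurface whose singular scheme is reduced of pure codimension one in it. This settles two conjectures and a question of Faber. It also follows that every component of the non-normal-crossing locus is an associated component of the singular scheme. We deduce that the theorem of Rose–Terao and Yuzvinsky on generic hyperplane arrangements holds at every isolated non-normal-crossing point of every hypersurface. Over $\mathbb C$ we prove a stronger criterion, valid in any codimension.

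## 1. Introduction

Let $X$ be a smooth variety over an algebraically closed field $k$ of any characteristic, or a complex manifold (then $k=\mathbb C$). Let $n=\dim X\ge2$. Points are closed points.

Let $D\subset X$ be a reduced hypersurface with local equation $F$ and normalization $\nu:\widetilde D\to D$. Its *Jacobian ideal* and *conductor* are the ideal sheaves
$$\mathcal J_D=(F,\partial_1F,\dots,\partial_nF),\qquad \mathcal C_D=\operatorname{Ann}_{\mathcal O_X}(\nu_*\mathcal O_{\widetilde D}/\mathcal O_D).$$
It is classical that $\mathcal J_D\subset\mathcal C_D$.

We say that $D$ has *normal crossings* at $p$ if $F$ is a unit times $x_1\cdots x_r$ in suitable formal coordinates at $p$. In the analytic case the coordinates can then be taken convergent. Let $N(D)$ be the set of points of $D$ where this fails. We say that $D$ has *normal crossings in codimension one* if $N(D)$ has codimension at least two in $D$.

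The divisor $D$ is *free* at $p$ if the module $\operatorname{Der}(-\log D)=\{\theta:\theta F\in(F)\}$ is free at $p$ [Sa]. This module is the syzygy module of $F,\partial_1F,\dots,\partial_nF$. So at a singular point $p$ of $D$,
$$\operatorname{pd}\operatorname{Der}(-\log D)_p=n-2-\operatorname{depth}(\mathcal O_X/\mathcal J_D)_p. \tag{1}$$

### Previous results

**Maximal projective dimension.** Rose–Terao [RT] and Yuzvinsky [Yu] proved that a generic central arrangement of more than $n$ hyperplanes in $k^n$ has $\operatorname{pd}\operatorname{Der}(-\log D)=n-2$. Equivalently, its Jacobian ring has depth zero. Rose and Terao also resolved the modules $\Omega^q(\log D)$ of logarithmic forms.

Burity, Ramos, Simis and Tohăneanu [BRST] asked which other reduced forms have a Jacobian ring of depth zero. They proved this for products of general forms, and for several classes of products with a smooth factor. Resolutions for further normal crossing arrangements appear in [DS1, DS2]. Embedded primes of Jacobian ideals are studied in [DSSWW].

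**Characterizing normal crossings.** Faber [Fa] posed the following problems for complex analytic germs. We use the numbering of the arXiv version.

- *Conjecture 1.* A free divisor with radical Jacobian ideal has smooth normalization. By her main theorem, it then has normal crossings.
- *Conjecture 2.* A radical, equidimensional Jacobian ideal of height two is Cohen–Macaulay.
- *Question 5.* Must a free divisor with normal crossings in codimension one have normal crossings? This is also known as Faber's conjecture [Li, Conjecture 3.6].

Faber [Fa] and Granger–Schulze [GS, Theorem 1.8] answered the question positively when $\widetilde D$ is smooth. Faber also treated divisors with normal irreducible components or with Gorenstein singular locus. Liao and Schulze [LS] settled the quasihomogeneous case. To our knowledge the general case has remained open, even for surfaces in $\mathbb C^3$ [Fa, Question 1].

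### New results

**Theorem A.** *We have $N(D)=\operatorname{Supp}(\mathcal C_D/\mathcal J_D)$. Moreover, for $p\in D$ the following are equivalent.*

1. *$D$ has normal crossings at $p$.*
2. *$\mathcal J_{D,p}=\mathcal C_{D,p}$.*
3. *$\mathcal J_{D,p}$ is the unit ideal or an intersection of prime ideals of height two.*
4. *$D$ is free at $p$ and has normal crossings in codimension one near $p$.*

This proves both conjectures and answers the question. Faber's Jacobian ideal omits the generator $F$. This makes no difference, since over $\mathbb C$ the germ $F$ lies in the radical of the ideal of its partial derivatives.

**Theorem B.**

1. *The prime ideal of every irreducible component of the germ $(N(D),p)$ is an associated prime of $(\mathcal O_X/\mathcal J_D)_p$. If such a component has codimension $c$ in $X$, then $\operatorname{pd}\operatorname{Der}(-\log D)_p\ge c-2$.*
2. *If $n\ge3$ and $p$ is an isolated point of $N(D)$, then $(\mathcal O_X/\mathcal J_D)_p$ has depth zero, and*
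$$\operatorname{pd}\Omega^q(\log D)_p=\min(q,n-2)\qquad(1\le q\le n-1).$$

The origin of a generic arrangement of more than $n$ hyperplanes is such an isolated point. Theorem B assumes neither homogeneity nor smoothness of the components.

For forms, it is enough to have normal crossings along a single component.

**Theorem C.** *Let $n\ge3$, and let $F=fg\in S=k[x_1,\dots,x_n]$ be a reduced form with $\deg f\ge1$ and $\deg g\ge0$. Suppose that $V(F)\subset\mathbb P^{n-1}$ has normal crossings at every point of $V(f)$. Then*
$$\operatorname{depth}S/(F,\partial_1F,\dots,\partial_nF)=0,$$
*unless, in suitable linear coordinates, $f=x_1\cdots x_r$ and $\partial_1g=\dots=\partial_rg=0$. In characteristic zero, the depth is never zero in this exceptional case.*

The singularities of $V(g)$ away from $V(f)$ are arbitrary. The generator $F$ is redundant if $\operatorname{char}k\nmid\deg F$. For $n\ge 3$, Theorem C then contains the depth statements of [BRST, Theorems 2.4 and 3.6] and, for reduced forms, of [BRST, Proposition 4.2].

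Our last result concerns arbitrary codimension.

**Theorem D.** *Let $V$ be a reduced complex algebraic variety of pure dimension $m\ge1$, and let $\pi:Y\to V$ be a resolution. The natural map $\Omega^m_V\to\pi_*\omega_Y$ is surjective at $p$ if and only if all branches $V_j$ of $V$ at $p$ are smooth and the lines $\bigwedge^mT_pV_j\subset\bigwedge^mT_pV$ are linearly independent.*

In particular, a normal complex variety is smooth as soon as $\Omega_V^m\to\pi_*\omega_Y$ is surjective. For Cohen–Macaulay rings, regularity criteria in terms of the map $\Omega^m_V\to\omega_V$ go back to Kunz and Waldi [KW, §5], and Proposition 3.1 below is in that spirit. Theorem D makes no depth assumption.

### Outline

Suppose that $\mathcal J_D=\mathcal C_D$. A trace computation shows that $D$ has normal crossings wherever $\widetilde D$ is Cohen–Macaulay (§3). This covers everything outside a set of codimension at least four in $X$. A connectedness argument then shows that $\widetilde D$ is Cohen–Macaulay everywhere (§4), which proves Theorem A. Theorems B and C are proved in §§5–6. The proof of Theorem D in §7 is independent of the rest.

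## 2. The conductor and the trace

In §§2–3, let $R=k[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$, and let $\operatorname{Der}R=\bigoplus R\,\partial_i$. Let $F=f_1\cdots f_r\in\mathfrak m$ be squarefree, with the $f_j$ irreducible.

Put $A=R/(F)$. Let $L$ be its total ring of fractions and $B$ its normalization. Then $B=\prod B_j$, where the normalization $B_j$ of $R/(f_j)$ is a complete local domain with residue field $k$. Define ideals of $A$ by
$$J=(\partial_1F,\dots,\partial_nF)A,\qquad C=\{a\in L:aB\subset A\}.$$

The local rings of $X$ are excellent, so normalization commutes with completion. Thus, for $R=\widehat{\mathcal O}_{X,p}$, the ideals $J$ and $C$ are the extensions of $\mathcal J_{D,p}$ and $\mathcal C_{D,p}$ to $A$.

Call coordinates $(x_1,\dots,x_{n-1},z)$ *admissible* if the following hold:

- $F$ is a unit times a Weierstrass polynomial $w\in P[z]$, where $P=k[[x_1,\dots,x_{n-1}]]$;
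- $w_z=\partial w/\partial z$ is a nonzerodivisor of $A$.

In such coordinates, put $K=\operatorname{Frac}P$. Then $A=P[z]/(w)$, and $L=K[z]/(w)$ is a product of separable field extensions of $K$. The derivations $\partial_1,\dots,\partial_{n-1}$ of $P$ extend uniquely to $L$. Differentiating $w(z)=0$ gives $\partial_iz=-w_{x_i}/w_z$. Hence
$$w_z^{-1}J=A+\sum_{i<n}A\,\partial_iz. \tag{2}$$

For $M=A$ or $M=B$, put
$$M^\vee=\{\lambda\in L:\operatorname{Tr}_{L/K}(\lambda M)\subset P\}.$$
The trace identifies $M^\vee$ with $\operatorname{Hom}_P(M,P)$. Since $P$ is normal, $B\subset B^\vee$.

The following facts are classical. We include proofs that work in every characteristic.

**Lemma 2.1.**

(a) *There are admissible coordinates with $\deg w=\operatorname{ord}F$.*

(b) *In any admissible coordinates, $A^\vee=w_z^{-1}A$ and $B^\vee=w_z^{-1}C$.*

(c) *$J\subset C$.*

(d) *In any admissible coordinates, $\partial_iB\subset B^\vee$ for $i<n$.*

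*Proof.* (a) First, an irreducible $f\in R$ cannot divide all of its partial derivatives. To see this, we may assume that $f$ is a Weierstrass polynomial in $z$. Its partial derivatives have smaller degree in $z$, so they vanish if they are divisible by $f$. Then $f$ is constant or, in positive characteristic, a proper power. Both are impossible.

For $v\in k^n$, let $\partial_v$ be the directional derivative. Since $f_j\mid\partial_vF$ if and only if $f_j\mid\partial_vf_j$, the element $\partial_vF$ is a nonzerodivisor of $A$ for $v$ outside finitely many proper subspaces. Require also that the initial form of $F$ not vanish at $v$. These conditions define a nonempty Zariski open set of vectors $v$. For each of them, linear coordinates with $\partial/\partial z=\partial_v$ are as required, by Weierstrass preparation.

(b) Let $e=\deg w$. Euler's formula says that $\operatorname{Tr}(z^i/w_z)$ is $0$ for $0\le i<e-1$ and is $1$ for $i=e-1$. It gives $A^\vee=w_z^{-1}A$ [Se, III, §6]. Now $\lambda\in B^\vee$ if and only if $\lambda B\subset A^\vee$, that is, if and only if $w_z\lambda\in C$.

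(c) Since $1\in B^\vee$, part (b) gives $w_z\in C$. Thus $\partial_vF\in C$ for all $v$ in the open set found in (a). These vectors span $k^n$.

(d) The trace and the derivations respect the decomposition $B=\prod B_j$. So we may assume that $L$ is a field and $B$ is local.

Let $y\in\mathfrak m_B$ be a primitive element of $L/K$, with minimal polynomial $h\in P[Y]$. The ring $P[y]=P[Y]/(h)$ is local and $y$ lies in its maximal ideal. Hence $h$ is a Weierstrass polynomial, and $P[y]=P[[Y]]/(h)$ is a hypersurface ring in admissible coordinates. Its normalization is $B$. Parts (b) and (c), applied to $h$, give
$$\partial_iy=-h_{x_i}(y)/h_Y(y)\in B^\vee .$$

The element $z$ is primitive. For any $b\in\mathfrak m_B$, so is $b+tz$ for all but finitely many $t\in k$. Therefore $\partial_ib=\partial_i(b+tz)-t\,\partial_iz\in B^\vee$. Since $B=k+\mathfrak m_B$, this proves (d). ∎

**Lemma 2.2.** *Suppose that every $R/(f_j)$ is normal. Then $C=\sum_j(F/f_j)A$, and*
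$$C/J\cong\operatorname{coker}\Big(\operatorname{Der}R\to\bigoplus_jR/(f_j),\quad\theta\mapsto(\theta f_j)_j\Big).$$
*In particular, in this case $J=C$ if and only if $F$ has normal crossings.*

*Proof.* Here $B=\prod R/(f_j)$. An element of $A$ vanishes in all factors other than the $j$th exactly when it is a multiple of $F/f_j$. Since $C$ is the largest ideal of $B$ contained in $A$, the map $(b_j)\mapsto\sum b_jF/f_j$ is an isomorphism $B\to C$. It sends $(\theta f_j)_j$ to $\theta F$, which gives the formula for $C/J$.

By Nakayama's lemma, the cokernel vanishes exactly when $df_1(0),\dots,df_r(0)$ are linearly independent. ∎

## 3. The case of a Cohen–Macaulay normalization

**Proposition 3.1.** *If $J=C$ and $B$ is Cohen–Macaulay, then $F$ has normal crossings.*

*Proof.* Let $e=\operatorname{ord}F$, and choose admissible coordinates with $\deg w=e$. Each $B_j$ is Cohen–Macaulay of dimension $n-1$ and finite over $P$. So $B$ is a free $P$-module. By hypothesis and Lemma 2.1(b),
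$$B^\vee=w_z^{-1}J. \tag{3}$$

*Step 1: $z\in\mathfrak m_PB$.* We have $J\subset\mathfrak m^{e-1}A$. Also $\mathfrak m^eA\subset\mathfrak m_PA$, because $A/\mathfrak m_PA=k[z]/(z^e)$. Hence
$$zB^\vee=w_z^{-1}zJ\subset w_z^{-1}\mathfrak m_PA=\mathfrak m_PA^\vee .$$
Thus $\operatorname{Tr}(z\lambda)\in\mathfrak m_P$ for every $\lambda\in B^\vee$. In other words, every $P$-linear map $B\to P$ sends $z$ into $\mathfrak m_P$. Since $B$ is free, $z\in\mathfrak m_PB$.

*Step 2: $B^\vee=B$.* Write $z=\sum_{l<n}x_lb_l$ with $b_l\in B$. By Lemma 2.1(d),
$$\partial_iz=b_i+\sum_{l<n}x_l\,\partial_ib_l\in B+\mathfrak m_PB^\vee .$$
By (2) and (3), it follows that $B^\vee= B+\mathfrak m_PB^\vee$. Nakayama's lemma gives $B^\vee=B$.

*Step 3: conclusion.* By Step 2, the trace form of the free $P$-algebra $B$ is perfect. So the finite $k$-algebra $B/\mathfrak m_PB$ has a nondegenerate trace form, and is therefore reduced. Hence $B_j/\mathfrak m_PB_j=k$, and $B_j=P$, for each $j$.

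Since $P\subset R/(f_j)\subset B_j$, every $R/(f_j)$ is regular. Lemma 2.2 finishes the proof. ∎

## 4. Proof of Theorem A

We use the following form of Grothendieck's connectedness theorem ([Gr, Exposé XIII, Théorème 2.1]; see also [BS, §19.2]).

> Let $S$ be a complete Noetherian local domain of dimension $d$, and let $I$ be a proper ideal generated by $t$ elements. If $Z\subset\operatorname{Spec}S/I$ is closed and $\dim Z<d-t-1$, then $\operatorname{Spec}(S/I)\smallsetminus Z$ is connected.

The next lemma is a local version of the argument of Fulton and Hansen [FH] for unramified maps to projective space.

**Lemma 4.1.** *Let $n\ge4$. Suppose that $\widetilde D\to X$ is unramified over the complement of a closed set $W\subset X$ with $\dim W\le n-4$. Then at every point $p\in D$, every formal branch $R/(f_j)$ of $D$ is normal. In particular, $\widetilde D$ is Cohen–Macaulay.*

*Proof.* Fix $j$. We have $B_j=\widehat{\mathcal O}_{\widetilde D,q}$ for some $q\in\nu^{-1}(p)$. Let $Z\subset\operatorname{Spec}R$ be the union of the closed point and the support of $\Omega_{B_j/R}$. This module is a direct summand of the completed stalk of $\nu_*\Omega_{\widetilde D/X}$. Hence $\dim Z\le n-4$. Put $U=\operatorname{Spec}R\smallsetminus Z$.

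Let $S$ be the completed local ring of $\widetilde D\times\widetilde D$ at $(q,q)$. This product is normal, so $S$ is a complete normal local domain of dimension $2n-2$. The ring
$$T=B_j\otimes_RB_j$$
is the quotient of $S$ by the $n$ elements $x_i\otimes1-1\otimes x_i$. It is finite over $R$, so the preimage of $Z$ in $\operatorname{Spec}T$ has dimension at most
$$n-4<(2n-2)-n-1.$$
By the connectedness theorem, the part of $\operatorname{Spec}T$ lying over $U$ is connected.

Over $U$, the diagonal $\operatorname{Spec}B_j\to\operatorname{Spec}T$ is an open and closed immersion, since $B_j$ is unramified there. It is nonempty, since $\dim B_j>\dim Z$. It is therefore an isomorphism over $U$.

So for $\mathfrak p\in U$, the dimension $\delta$ of $B_j\otimes_R\kappa(\mathfrak p)$ over $\kappa(\mathfrak p)$ satisfies $\delta^2=\delta$. By Nakayama's lemma, $R\to B_j$ is surjective over $U$. Thus $R/(f_j)$ agrees with its normalization outside $Z$, and in particular is regular in codimension one. As a hypersurface ring it is Cohen–Macaulay. By Serre's criterion it is normal, so it equals $B_j$. ∎

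The codimension bound cannot be lowered: consider the cone over a nodal plane cubic.

**Proof that $N(D)=\operatorname{Supp}(\mathcal C_D/\mathcal J_D)$.** By Lemma 2.2, the two ideals agree at normal crossing points. For the converse, remove the closed set $\operatorname{Supp}(\mathcal C_D/\mathcal J_D)$ from $X$. We may then assume that $\mathcal J_D=\mathcal C_D$, and we must show that $N(D)=\emptyset$.

Let
$$W=\bigcup_{i=2}^n\operatorname{Supp}\,\mathcal Ext^i_{\mathcal O_X}(\nu_*\mathcal O_{\widetilde D},\mathcal O_X).$$
This closed set is the image of the non-Cohen–Macaulay locus of $\widetilde D$. Normal local rings of dimension at most two are Cohen–Macaulay. So $W$ has codimension at least three in $D$, and at least four in $X$.

By Proposition 3.1, $N(D)\subset W$. If $n\le3$, then $W$ is empty and we are done.

Suppose that $n\ge4$. Outside $W$ the divisor has normal crossings, so $\widetilde D\to X$ is unramified there. Lemma 4.1 shows that $\widetilde D$ is Cohen–Macaulay. Hence $W$ is empty in this case too. ∎

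**Proof of the equivalences.** We have just proved (1)⇔(2), and also that $N(D)$ is closed.

(1)⇒(3) and (1)⇒(4). For $F=x_1\cdots x_r$, the Jacobian ideal is $\bigcap_{i<j\le r}(x_i,x_j)$. The logarithmic derivations have the basis $x_1\partial_1,\dots,x_r\partial_r,\partial_{r+1},\dots,\partial_n$. The properties in question descend from the completion. Since $N(D)$ is closed, it is empty near $p$.

(3)⇒(2). Let $\mathfrak q$ be a minimal prime of $\mathcal J_{D,p}$. The localization of $\mathcal O_{D,p}$ at $\mathfrak q$ has dimension one. It is not regular, by the Jacobian criterion, and so it is not normal. Hence $\mathcal C_{D,p}\subset\mathfrak q$. Intersecting over all such $\mathfrak q$ gives $\mathcal C_{D,p}\subset\mathcal J_{D,p}$.

(4)⇒(2). Freeness gives $\operatorname{pd}(\mathcal O_X/\mathcal J_D)_p\le2$. By the Auslander–Buchsbaum formula, all associated primes of this module have height at most two. Its submodule $(\mathcal C_D/\mathcal J_D)_p$ is supported on $N(D)$, which has codimension at least three in $X$. So the submodule is zero. ∎

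**Corollary 4.2.** *A free divisor $D$ in a complex manifold has normal crossings if either of the following holds:*

- *all local fundamental groups of its complement are abelian;*
- *all residues of logarithmic $1$-forms along $D$ are holomorphic on $\widetilde D$.*

*Proof.* By [Sa, (2.13)] and the main theorem of [GS], each condition implies that $D$ has normal crossings in codimension one. Apply Theorem A. ∎

## 5. Proof of Theorem B

**Part (1).** By Theorem A, the prime $\mathfrak q$ of a component of $(N(D),p)$ is a minimal prime of $(\mathcal C_D/\mathcal J_D)_p$. It is therefore associated to this module, and hence to the larger module $(\mathcal O_X/\mathcal J_D)_p$. Localizing at $\mathfrak q$ gives $\operatorname{pd}(\mathcal O_X/\mathcal J_D)_p\ge c$. Now use formula (1).

**Part (2).** Part (1) gives depth zero and $\operatorname{pd}\operatorname{Der}(-\log D)_p=n-2$. Recall that
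$$\Omega^q(\log D)\cong\Big(\bigwedge\nolimits^q\operatorname{Der}(-\log D)\Big)^*,$$
since both sheaves are reflexive and they agree outside $\operatorname{Sing}D$. Also, contraction with $dx_1\wedge\dots\wedge dx_n/F$ identifies $\operatorname{Der}(-\log D)_p$ with $\Omega^{n-1}(\log D)_p$. This settles the case $q=n-1$.

If $n=3$, the reflexive module $\Omega^1(\log D)_p$ has projective dimension at most one. It is not free, because its dual is not free. This settles the case $n=3$.

Now let $n\ge4$ and $1\le q\le n-2$. We pass to the completion $R$. By Lemma 4.1, applied near $p$ with $W=\{p\}$, all the branches $R/(f_j)$ are normal. Consider the map
$$\operatorname{Der}R\oplus R^r\to R^r,\qquad(\theta,a)\mapsto(\theta f_j-a_jf_j)_j .$$
Its kernel is the completion of $\operatorname{Der}(-\log D)_p$. By Lemma 2.2 its cokernel is $C/J$, which is nonzero and of finite length by Theorem A.

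Split off a maximal isomorphism summand from this map, and dualize. We obtain a map of free modules $\varphi:G_1\to G_0$ with entries in $\mathfrak m$, where
$$\operatorname{rank}G_1=s,\qquad\operatorname{rank}G_0=n+s,\qquad s=r-\dim_k\langle df_1(0),\dots,df_r(0)\rangle\ge1 .$$
On the punctured spectrum, $\varphi$ is locally split injective. The dual of $M=\operatorname{coker}\varphi$ is the completion of $\operatorname{Der}(-\log D)_p$.

Following Lebelt [Le] and Rose–Terao [RT], we use the complex
$$0\to\Gamma^qG_1\to\Gamma^{q-1}G_1\otimes G_0\to\dots\to G_1\otimes\bigwedge\nolimits^{q-1}G_0\to\bigwedge\nolimits^qG_0, \tag{4}$$
where $\Gamma^i$ denotes the $i$th divided power. Its zeroth homology is $\bigwedge^qM$. Its higher homology vanishes wherever $\varphi$ is split injective, and so has finite length. Since $q\le n$, the Peskine–Szpiro acyclicity lemma [Ei, Lemma 20.11] shows that (4) is a resolution.

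This resolution is minimal, and $\Gamma^qG_1\neq0$. Thus $\bigwedge^qM$ has projective dimension $q$ and depth $n-q\ge2$. It is locally free on the punctured spectrum, so it is reflexive.

The natural map $\bigwedge^qM\to(\bigwedge^q(M^*))^*$ is an isomorphism on the punctured spectrum. Both modules are reflexive, so it is an isomorphism. Hence (4) is the minimal free resolution of the completion of $\Omega^q(\log D)_p$, and $\operatorname{pd}\Omega^q(\log D)_p=q$. ∎

The proof gives more. For $n\ge4$ and $q\le n-2$, the Betti numbers of $\Omega^q(\log D)_p$ are
$$\binom{s+i-1}{i}\binom{n+s}{q-i}\qquad(0\le i\le q).$$
These are exactly the Betti numbers for a generic arrangement of $n+s$ hyperplanes.

## 6. A relative version, and the proof of Theorem C

Write $D=D'\cup D''$, where $D'$ and $D''$ have no common component. We allow $D''=\emptyset$. At $p\in D'$, let $f=f_1\cdots f_r$ and $g$ be equations of $D'$ and $D''$ in $R=\widehat{\mathcal O}_{X,p}$, with the $f_i$ irreducible.

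We say that $D'$ *splits off* at $p$ if there are $\theta_1,\dots,\theta_r\in\operatorname{Der}R$ such that
$$\theta_jg\in(g)\quad\text{and}\quad(\theta_jf_i)(0)=\delta_{ij}\qquad\text{for all }i,j. \tag{5}$$
This holds if $D$ has normal crossings at $p$. It implies that $D'$ has normal crossings at $p$.

**Proposition 6.1.** *Let $\mathcal I_{D''}$ be the ideal sheaf of $D''$. The support of*
$$\mathcal N=(\mathcal I_{D''}\,\mathcal C_{D'}+\mathcal J_D)/\mathcal J_D\ \subset\ \mathcal O_X/\mathcal J_D$$
*is exactly the set of points of $D'$ at which $D'$ does not split off. Hence every irreducible component of that set is an associated component of $\mathcal O_X/\mathcal J_D$.*

*Proof.* Outside $D'$ we have $\mathcal I_{D''}\subset\mathcal J_D$, so $\mathcal N=0$ there. Let $p\in D'$ and put $F=fg$.

Suppose that $\mathcal N_p=0$. For each $h\in\mathcal C_{D',p}R$, there are $\theta\in\operatorname{Der}R$ and $a\in R$ with
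$$gh=\theta F+aF=g\,\theta f+f\,\theta g+afg .$$
Since $f$ and $g$ are coprime, it follows that
$$\theta g\in(g)\qquad\text{and}\qquad h\equiv\theta f\pmod f .$$
Thus $\mathcal C_{D',p}=\mathcal J_{D',p}$, and $D'$ has normal crossings at $p$ by Theorem A.

By Lemma 2.2 we may now take $h=f/f_j$. Let $\theta_j$ be the corresponding derivation. Reducing modulo $f_i$ gives $\theta_jf_i\equiv\delta_{ij}\pmod{f_i}$. This proves (5).

Conversely, suppose that (5) holds. By Nakayama's lemma, the map
$$\{\theta:\theta g\in(g)\}\to\bigoplus_iR/(f_i),\qquad\theta\mapsto(\theta f_i)_i,$$
is surjective. So we can choose the $\theta_j$ with $\theta_jf_i\equiv\delta_{ij}\pmod{f_i}$. Then $\theta_jF\equiv gf/f_j\pmod F$. By Lemma 2.2, the elements $f/f_j$ generate $\mathcal C_{D',p}R$. Hence $\mathcal N_p=0$. ∎

**Proof of Theorem C.** Take $X=k^n$, $D'=V(f)$ and $D''=V(g)$. By hypothesis, $D$ has normal crossings along $D'\smallsetminus\{0\}$. So $\mathcal N$ is supported at most at the origin. If $\mathcal N\ne0$, the depth is zero.

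If $\mathcal N=0$, then (5) holds at the origin. The form $f$ equals its own initial form. So $f=l_1\cdots l_r$, where the linear parts $l_i$ of the $f_i$ are linearly independent.

Let $v_j$ be the constant part of $\theta_j$. Then $l_i(v_j)=\delta_{ij}$. Taking terms of degree $\deg g-1$ in the relation $\theta_jg\in(g)$ gives $\partial_{v_j}g=0$. Complete $v_1,\dots,v_r$ to a basis of $k^n$ by adding a basis of $\bigcap\ker l_i$. In the dual coordinates, $f=x_1\cdots x_r$ and $\partial_1g=\dots=\partial_rg=0$.

Finally, suppose that we are in the exceptional case and that $\operatorname{char}k=0$. Then $F=x_1G$ with $G\in S'=k[x_2,\dots,x_n]$. If $G$ is constant, the Jacobian ring is the zero ring. Otherwise it equals
$$S'/(G)\ \oplus\ \bigoplus_{j\ge1}x_1^j\,S'/(G,\partial_2G,\dots,\partial_nG).$$
Since $S'/(G)$ has depth $n-2\ge1$, a socle element has no component in the first summand. Multiplication by $x_1$ is injective on the sum of the other summands. So the socle is zero. ∎

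## 7. Proof of Theorem D

The main case is that of a normal variety. We use the Skoda complexes of Ein and Lazarsfeld [La, §9.6]. We also use the following case of relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-3].

> If $\pi:Y\to V$ is a projective birational morphism of complex varieties, $Y$ is smooth, and $\mathcal L$ is a $\pi$-nef line bundle, then $R^i\pi_*(\omega_Y\otimes\mathcal L)=0$ for all $i>0$.

**Proposition 7.1.** *If $V$ is normal and $\Omega_V^m\to\pi_*\omega_Y$ is surjective at $p$, then $V$ is smooth at $p$.*

*Proof.* Let $(B,\mathfrak n)$ be the local ring of $V$ at $p$. The sheaf $\pi_*\omega_Y$ does not depend on the resolution. So we may assume that $\pi$ is projective and that $\mathfrak n\mathcal O_Y=\mathcal O_Y(-E)$ for an effective divisor $E$. Put
$$M_j=\big(\pi_*\omega_Y(-jE)\big)_p,\qquad M=M_0 .$$
Then $M_{j+1}\subset M_j$ and $\mathfrak nM_j\subset M_{j+1}$.

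*Step 1: $M_0=M_1=\dots=M_{m-1}$.* The module $\Omega^m_{V,p}$ is generated by forms $dy_1\wedge\dots\wedge dy_m$ with $y_i\in\mathfrak n$. Let $t$ be a local equation of $E$, and write $y_i=tu_i$ on $Y$. Then $dy_i=t\,du_i+u_i\,dt$. Since $dt\wedge dt=0$, the wedge product is divisible by $t^{m-1}$. So the image of $\Omega^m_{V,p}$ lies in $M_{m-1}$. By hypothesis, that image is $M_0$.

*Step 2: $M$ is a maximal Cohen–Macaulay module.* Choose $\mathbf x=(x_1,\dots,x_m)$ generating a reduction of $\mathfrak n$. Over a neighbourhood of $p$, these elements generate $\mathcal O_Y(-E)$. They therefore define an exact Koszul complex on $Y$ with terms
$$\bigwedge\nolimits^i\mathbb C^m\otimes\omega_Y(-(m-i)E)\qquad(0\le i\le m).$$
Since $-E$ is $\pi$-nef, none of these terms has higher direct images. Pushing forward gives an exact sequence
$$0\to M_0\to M_1^{\oplus m}\to\dots\to M_{m-1}^{\oplus m}\to M_m\to0 .$$
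By Step 1, this says that the Koszul homology $H_i(\mathbf x;M)$ vanishes for $i>0$, and that $\mathbf xM=M_m$. Thus $M$ is maximal Cohen–Macaulay. Moreover,
$$\mathfrak nM=\mathfrak nM_{m-1}\subset M_m=\mathbf xM. \tag{6}$$

*Step 3: $B$ is regular.* The module $M$ is contained in the canonical module $\omega_B$ and agrees with it in codimension one. Since $M$ satisfies Serre's condition $S_2$, we have $M=\omega_B$.

Put $P=\mathbb C[[x_1,\dots,x_m]]$. The normal domain $\widehat B$ is a finite reflexive $P$-module. Its dual $\operatorname{Hom}_P(\widehat B,P)\cong\widehat M$ is free by Step 2. So $\widehat B$ is free over $P$. Consequently
$$M/\mathbf xM\cong\operatorname{Hom}_{\mathbb C}(B/\mathbf xB,\mathbb C),$$
which is a faithful $B/\mathbf xB$-module. By (6), it is annihilated by $\mathfrak n$. Hence $\mathfrak n=\mathbf xB$, and $B$ is regular. ∎

**Proof of Theorem D.** Let $q_1,\dots,q_r$ be the points of the normalization $\widetilde V$ over $p$. They correspond to the branches $V_1,\dots,V_r$. The map $\pi$ factors through $\pi':Y\to\widetilde V$, and
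$$(\pi_*\omega_Y)_p\otimes\widehat{\mathcal O}_{V,p}=\bigoplus_j(\pi'_*\omega_Y)_{q_j}^{\wedge}.$$

Suppose that $\Omega_V^m\to\pi_*\omega_Y$ is surjective at $p$. Then $\Omega^m_{\widetilde V}\to\pi'_*\omega_Y$ is surjective at each $q_j$. By Proposition 7.1, $\widetilde V$ is smooth at $q_j$. Moreover, some $m$-form pulled back from $V$ is nonzero at $q_j$. So $\widetilde V\to V$ is an immersion at $q_j$, and the branch $V_j$ is smooth.

It remains to decide when the map is surjective, assuming that all branches are smooth. In that case the fibre of $\pi_*\omega_Y$ at $p$ is $\bigoplus_j\bigwedge^mT_p^*V_j$. By Nakayama's lemma, surjectivity at $p$ is equivalent to surjectivity of
$$\bigwedge\nolimits^mT_p^*V\to\bigoplus_j\bigwedge\nolimits^mT_p^*V_j .$$
Dually, this says that the lines $\bigwedge^mT_pV_j$ are linearly independent. ∎

For a hypersurface $D$ in a smooth complex variety, the adjoint ideal is defined by the exact sequence
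$$0\to\omega_X\to\omega_X(D)\otimes\operatorname{adj}(D)\to\pi_*\omega_Y\to0$$
given by the Poincaré residue [La, §9.3.E]. It satisfies $\mathcal J_D\subset\operatorname{adj}(D)\subset\mathcal C_D$, and $\operatorname{adj}(D)/\mathcal J_D$ is locally isomorphic to the cokernel of $\Omega_D^{n-1}\to\pi_*\omega_Y$. For hyperplanes, the independence condition in Theorem D is independence of their linear equations. We obtain the following sharpening of Theorem A.

**Corollary 7.2.** *A reduced hypersurface $D$ in a smooth complex variety has normal crossings at $p$ if and only if $\mathcal J_{D,p}=\operatorname{adj}(D)_p$.*
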